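# The kernel of $\Theta^3_{\mathbb Z}\to\Theta^3_{\mathbb Q}$ has infinite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the homology 3-spheres bounding rational homology balls generate a subgroup of infinite rank in the integral homology cobordism group. We also show that the Brieskorn spheres $\Sigma(2,3,12j+7)$ are linearly independent. The proof combines the Chern–Simons filtration with the determinant line of the real Dirac operator, evaluated using instantons on lens space cylinders.

## 1. Introduction

Let $\mathcal K$ be the kernel of the natural map $\Theta^3_{\mathbb Z}\to\Theta^3_{\mathbb Q}$ between the smooth homology cobordism groups.

**Previous results.** Fintushel and Stern [FS1] showed that $\Sigma(2,3,7)$ lies in $\mathcal K$. It has infinite order (see [FF]), so $\mathbb Z\subset\mathcal K$. Akbulut and Larson [AL] showed that $\Sigma(2,3,19)$, $\Sigma(2,4n+1,12n+5)$ and $\Sigma(3,3n+1,12n+5)$ also lie in $\mathcal K$. They asked whether some subset of these examples is linearly independent. Şavk [Ş] found further elements. To my knowledge, the best lower bound for the rank of $\mathcal K$ has remained one.

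Many independent families in $\Theta^3_{\mathbb Z}$ are known [Fu1, FS2, NST, DHST], but none of them is known to lie in $\mathcal K$.

**Theorem A.** *The spheres $\Sigma(2,3,7)$, $\Sigma(2,3,19)$ and $\Sigma(2,4n+1,12n+5)$, where $n$ is odd and $12n+5$ is prime, are linearly independent in $\Theta^3_{\mathbb Z}$. Hence $\mathcal K$ contains $\mathbb Z^\infty$.*

The family is infinite by Dirichlet's theorem for primes congruent to $17$ modulo $24$.

Furuta [Fu1] and Fintushel–Stern [FS2] proved that the spheres $\Sigma(2,3,6k-1)$ are independent. We obtain the same conclusion for $\Sigma(2,3,6k+1)$ with $k$ odd. Some restriction on $k$ is necessary, since $\Sigma(2,3,13)$ bounds a contractible manifold.

**Theorem B.** *The spheres $\Sigma(2,3,12j+7)$, $j\ge0$, are linearly independent in $\Theta^3_{\mathbb Z}$.*

All these spheres bound definite manifolds of both signs, so their filtered instanton invariants $r_s$ are trivial [NST]. The spheres in Theorem B also share a single involutive local equivalence class, by [DM].

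**Method.** The key idea comes from Sasahira's instanton homology for lens spaces [Sa1], which builds on Furuta's [Fu2]. A circle of gluing parameters can be counted mod 2 using the determinant line of the real coupled Dirac operator. On a lens space cylinder this count can be computed from torus-invariant instantons on $S^4$. The line bundle goes back to Donaldson [D1], and was used for torsion invariants in [FS3, Sa2].

We combine these counts with the energy filtration, in the spirit of [Fu1, Da, NST]. Our non-vanishing argument is a lens space version of Donaldson's argument for spin manifolds with $b^+=1$ [D1]. All moduli spaces used have charge less than one, so there is no bubbling.

## 2. An independence criterion

We use $SU(2)$ connections on oriented 4-manifolds with cylindrical ends, asymptotic to nondegenerate flat connections. The trivial connection is $\theta$. Put $\kappa(A)=\frac1{8\pi^2}\int\operatorname{tr}F_A^2$, and let $\operatorname{ind}A$ be the formal dimension of the unframed moduli space.

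The limits determine $\kappa$ modulo $\mathbb Z$, and raising $\kappa$ by $1$ raises the index by $8$. Under gluing along a flat connection $\sigma$, the charge $\kappa$ is additive and
$$\operatorname{ind}(A\#B)=\operatorname{ind}A+\operatorname{ind}B+\dim\operatorname{Stab}\sigma .\tag{1}$$
On the manifolds below, $b_1=0$ and the trivial connection has index $-3(1+b^+)$.

Let $\Sigma=\Sigma(2,p_1,p_2)$, with $p_1,p_2\ge3$ odd and coprime, and put $a=2p_1p_2$. Orient $\Sigma$ as the boundary of its negative definite plumbing. Collapsing the three legs of the plumbing gives an orbifold disc bundle $N$ with $\partial N=\Sigma$.

A *lift* $\beta$ is an irreducible flat connection on $\Sigma$, together with a homotopy class of connections on $\mathbb R\times\Sigma$ running from $\theta$ to it. Write $E(\beta)$ and $i(\beta)$ for the charge and index of this class.

**Proposition 2.1** (Fintushel–Stern [FS2]). *There are finitely many flat connections on $\Sigma$, all nondegenerate. Each irreducible one has an associated integer $e$, divisible by none of $2,p_1,p_2$, such that its lifts have*
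$$E=m-\frac{e^2}{4a},\qquad i=8m-3-R(e)\qquad(m\in\mathbb Z).$$
*Here $R(e)=2e^2/a+\tau_1+\tau_2$ is an odd integer, and*
$$\tau_\nu=\frac2{p_\nu}\sum_{k=1}^{p_\nu-1}\cot\frac{\pi ak}{p_\nu^2}\,\cot\frac{\pi k}{p_\nu}\,\sin^2\frac{\pi ek}{p_\nu}.$$

To fix conventions, we recall the reason. The adjoint flat bundle extends over $N$ with index $0$. There it is isomorphic to $\mathbb R\oplus L^e$, where $c_1(L)^2=-1/a$. The reducible connection on this bundle with trivial limit has charge $e^2/4a$ and index $R(e)$. Now apply (1).

In particular, **$i(\beta)$ is always even and $E(\beta)$ is never an integer.**

Call a pair of positive integers $(p,b)$ *allowed* if either

- $p=mb+1$ with $m$ even and $b$ odd, or
- $(p,b)=(12n+5,\,3n+2)$ with $n$ odd.

In both cases $p$ and $b$ are odd and coprime, and $2b<p$. Call $\Sigma$ *admissible* if:

1. there are allowed pairs $(p_1,b_1)$ and $(p_2,b_2)$ with
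$$\kappa_0:=\frac{b_1}{p_1}+\frac{b_2}{p_2}=\frac12-\frac1a;$$
2. $\Sigma$ bounds a positive definite 4-manifold with $H_1(\,\cdot\,;\mathbb Z)=0$.

Define the finite set
$$S(\Sigma)=\{E(\beta): i(\beta)=2,\ 0<E(\beta)\le\kappa_0\}.$$

**Theorem C.** *A family of admissible spheres whose sets $S(\Sigma)$ are pairwise disjoint is linearly independent in $\Theta^3_{\mathbb Z}$.*

We prove this in §§3–5 and deduce Theorems A and B in §6.

## 3. Moduli spaces and the Dirac line

### 3.1. Standard analysis

Each argument involves finitely many connected 4-manifolds $X$ with $H_1(X;\mathbb Z)=0$. They are of three kinds:

- manifolds $W$ with $H_2=0$, bounded by Brieskorn spheres;
- negative definite manifolds $V$ bounded by a Brieskorn sphere;
- the positive definite manifolds $C$ of §5, which also have lens space ends.

A boundary component $\Sigma$ is *outgoing*, and a component $-\Sigma$ is *incoming*. A *trajectory* is a nonconstant solution on a cylinder. We write $\breve M$ for a space of trajectories modulo translation.

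Lens spaces carry round metrics and no perturbation. Their trajectories are regular and irreducible [Sa1, §2.1]. On each Brieskorn sphere we use a small holonomy perturbation that vanishes near the flat connections and creates no critical points. We add small holonomy perturbations on the compact part of $X$.

For generic small choices, the following standard facts hold in the range $\kappa<1$. See [D2, Chapters 3–5], and [KM, §3] and [Da, §2] for the perturbations.

**(A1) Regularity and positivity.** Trajectories and irreducible solutions on $X$ are regular. Trajectories have $\kappa>0$, and solutions on $X$ have $\kappa\ge0$. The last inequality survives perturbation because $\kappa$ takes discrete values and has a lower bound that tends to zero with the perturbations.

**(A2) Reducibles.** The only reducible solution on $X$ is the trivial one, $\theta_X$. Its deformation space is zero, and its obstruction space is $\mathbb R^{b^+}\otimes\mathfrak{su}(2)$.

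Indeed, a reduction $L\oplus L^{-1}$ has $\kappa=-c_1(L)^2$. For nontrivial $L$, this is at least $1$ on $V$ and negative on $C$. For trivial $L$, uniqueness follows from $b_1=0$ and the smallness of the perturbation.

**(A3) Compactness.** Every sequence in a moduli space has a subsequence converging to a solution $A_0$ on $X$ together with chains of trajectories on the ends. No bubble can form, by (A1) and $\kappa<1$.

Define the *cost* of a trajectory in such a chain to be its index plus the dimension of the stabilizer of its limit on the side facing $X$. By (1), the original index is $\operatorname{ind}A_0$ plus the total cost.

**(A4) Gluing.** Near a broken solution with regular pieces, the moduli space is parametrized by the pieces, the neck lengths, and gluing parameters in the stabilizers, modulo automorphisms of the pieces.

Proposition 2.1 gives a parity rule on $\mathbb R\times\Sigma$.

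**(P)** A trajectory ending at an irreducible connection has even index, hence index at least $2$. A trajectory from an irreducible connection to $\theta$ has odd index. No trajectory with $\kappa<1$ runs from $\theta$ to $\theta$.

**Lemma 3.1.** *If $\Sigma$ is admissible, then every zero-dimensional space $\breve M(\alpha,\theta)$ with $\kappa<1$ has an even number of points.*

*Proof.* Reverse the orientation of the positive definite filling to obtain $V$, with incoming end $\Sigma$. Consider the moduli space on $V$ with limit $\alpha$ and the given charge. Its index is $1+3-3=1$.

A broken limit with $A_0$ irreducible would need a trajectory of cost $1$, which (P) excludes. If $A_0=\theta_V$, there is a single trajectory, and it lies in $\breve M(\alpha,\theta)$. The connection $\theta_V$ is regular, and its stabilizer absorbs the gluing parameter. So the ends of this 1-manifold correspond bijectively to the points of $\breve M(\alpha,\theta)$. ∎

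### 3.2. The line bundle

On a spin 4-manifold, the tensor product of a spinor bundle with an $SU(2)$ bundle has a real structure. Let $D_A$ be the resulting real Dirac operator.

On Brieskorn ends, use the weight $e^{\delta t}$, where $\delta>0$ is small and $t$ is the coordinate of $\mathbb R\times\Sigma$, as in [Sa1]. Lens space ends need no weight. Then $D_A$ is Fredholm. Under gluing, its index is additive and its determinant line is multiplicative.

At a trivial connection the index is even, because the operator is complex linear. For a lift $\beta$, let $j(\beta)$ be the Dirac index of the corresponding path from $\theta$.

Let $X$ be $\mathbb R\times\Sigma$ or a manifold $W$; both are spin. *Label* each end by a lift or by $\theta$, and put $E(\theta)=0$. The labels specify the moduli space with these limits and with
$$\kappa=\sum_{\rm outgoing}E-\sum_{\rm incoming}E .$$

At an end $s$ with irreducible label $\beta_s$, there are exactly two isomorphisms from the limit of $A$ to a fixed representative of $\beta_s$. They differ by sign, so they define a real line $\varepsilon_s(A)$. Set
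$$\Lambda_A=\det D_A\otimes\bigotimes_s\varepsilon_s(A)^{\otimes j(\beta_s)}.\tag{2}$$

The gauge transformation $-1$ acts on (2) with exponent $\operatorname{ind}D_A+\sum j(\beta_s)$. This is even, because closing off the ends with the labelling paths gives the homotopy class of the trivial connection. Hence $\Lambda$ descends to a real line bundle on the space of irreducible connections modulo gauge. The same definition will apply to $C$ in §5.

**Lemma 3.2.**

(a) *Gluing labelled pieces along Brieskorn ends identifies $\Lambda$ with the tensor product of the lines of the pieces. A piece $\theta_W$ contributes a constant line. Changing the order of two gluings changes the identification by a sign depending only on the labels.*

(b) *Glue a trajectory $B$ to a lens space end, and move the gluing parameter from $1$ to $-1$ in the stabilizer. On the resulting loop, $w_1(\Lambda)$ equals $\operatorname{ind}D_B$ mod $2$.*

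*Proof.* (a) Use linear gluing of determinant lines, whose reordering signs depend only on the indices. At an irreducible neck, the gluing identifies the two lines $\varepsilon$, so their factors in (2) cancel. These identifications are natural under isomorphisms of the pieces. The stabilizer of $\theta_W$ is $SU(2)$, which acts trivially on any real line.

(b) This is the argument of [Sa1, §2.2]. Linear gluing trivializes the determinant line along the path. The endpoints are identified by the gauge transformation equal to $-1$ on $B$ and $1$ elsewhere. It acts on (2) by $(-1)^{\operatorname{ind}D_B}$. ∎

We will repeatedly use the fact that $w_1(\Lambda)$ evaluates to zero on the boundary of a compact surface.

## 4. A cobordism inequality

For $k=0,2$, let $G_k(\Sigma)$ be the finite-dimensional $\mathbb F_2$-vector space spanned by the lifts with $i=k$ and $0<E<1$.

Let $\gamma\in G_0$ and $\beta\in G_2$ be generators. Then $\breve M(\theta,\beta)$ and $\breve M(\gamma,\beta)$ are closed 1-manifolds. Indeed, a broken limit would begin with a trajectory of index $1$ ending at an irreducible connection, contrary to (P). Define $d\in G_2$ and $v:G_0\to G_2$ by
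$$d=\sum_\beta w_1(\Lambda)[\breve M(\theta,\beta)]\,\beta,\qquad v\gamma=\sum_\beta w_1(\Lambda)[\breve M(\gamma,\beta)]\,\beta .$$

For $x\in G_2$, let $\ell(x)$ be the least value of $E$ on a generator occurring in $x$, with $\ell(0)=\infty$. Put
$$r(\Sigma)=\max_{\psi\in G_0}\ \ell(d+v\psi).$$
We will not need to know that $r(\Sigma)$ is independent of the metric and perturbation.

**Proposition 4.1.** *Let $W$ have $H_1=H_2=0$ and admissible ends. Let $Z_1,\dots,Z_m$ be its incoming ends, and let $Y$ be any one of its outgoing ends. Then*
$$r(Y)\ge\min_l r(Z_l),$$
*where the minimum is $\infty$ if $m=0$.*

*Proof.* Call the other outgoing ends *extra*, and label them by $\theta$. Label each $Z_l$ by $x_l$, which is $\theta$ or a generator of $G_0\oplus G_2$. Label $Y$ by a lift $\beta$ with $E(\beta)<1$. With the convention $i(\theta)=0$, the resulting moduli space $M(\mathbf x;\beta)$ has
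$$\operatorname{ind}=i(\beta)-\sum i(x_l),\qquad\kappa=E(\beta)-\sum E(x_l).$$
If it is nonempty, (A1) and the fact that $E(\beta)\notin\mathbb Z$ give
$$E(\beta)\ge\sum E(x_l)\qquad\text{and}\qquad E(\beta)>0.\tag{3}$$

In a broken limit with $A_0=\theta_W$, the first trajectory on $Y$ costs at least $2+3$. Since $\operatorname{ind}\theta_W=-3$, such limits occur only in index at least $2$. The spaces of index zero are therefore finite. When $\sum i(x_l)\in\{0,2\}$, define
$$F(\mathbf x)=\sum_\beta\#M(\mathbf x;\beta)\,\beta,$$
summing over generators with $i(\beta)=\sum i(x_l)$. Extend $F$ multilinearly.

Now suppose that every $i(x_l)=0$ and that $i(\beta)=2$, so $M(\mathbf x;\beta)$ is a surface. By (A3), (A4) and (P), it compactifies to a surface with corners, with the following faces.

(a) The trivial solution $\theta_W$ followed by $\breve M(\theta,\beta)$. This occurs exactly when every $x_l=\theta$.

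(b) An irreducible solution of index $0$, followed by $\breve M(\gamma,\beta)$ on $Y$, with $\gamma\in G_0(Y)$.

(c) A space $\breve M(x_l,\beta')$ on some $Z_l$, with $\beta'\in G_2(Z_l)$, followed by an irreducible solution of index $0$.

(d) An irreducible solution of index $1$, followed by a trajectory $\alpha\to\theta$ of index $1$ on an extra end.

To see that the list is complete, note that when $A_0$ is irreducible the total cost is at most $2$. So no break occurs at $\theta$, and cost $1$ is possible only on an extra end. The lifts in (b) and (c) have energies in $(0,1)$, by (A1) and (3).

Faces (a)–(c) are closed 1-manifolds. Corners arise only from breaks of type (d) on two different extra ends. Thus the faces of type (d) together form a closed 1-manifold $\partial'$.

We claim that $w_1(\Lambda)[\partial']=0$. Each face in $\partial'$ is a product $\overline M_\alpha\times\breve M(\alpha,\theta)$. Here $\overline M_\alpha$ is a compactified one-dimensional moduli space on $W$, and $\alpha$ is lifted so that the trajectory has charge $-E(\alpha)$.

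Choose a nonzero vector in $\Lambda$ at each point of the zero-dimensional spaces involved. By Lemma 3.2(a), this trivializes $\Lambda$ over $\partial\overline M_\alpha$. Let $n_\alpha\in\mathbb F_2$ be the resulting relative Stiefel–Whitney number. At a corner, the trivializations from the two faces agree up to a sign depending only on the labels. Hence, for some $n_{\alpha\alpha'}\in\mathbb F_2$,
$$w_1(\Lambda)[\partial']=\sum_\alpha n_\alpha\,\#\breve M(\alpha,\theta)+\sum_{\{\alpha,\alpha'\}}n_{\alpha\alpha'}\,\#\breve M(\alpha,\theta)\,\#\breve M(\alpha',\theta).$$
This vanishes by Lemma 3.1, proving the claim.

The contributions of (a), (b) and (c) therefore sum to zero. Choose $\psi_l\in G_0(Z_l)$ realizing $r(Z_l)$, and put $z_l=\theta+\psi_l$. Sum the boundary relation over the terms $\mathbf x$ of $z_1\otimes\dots\otimes z_m$, and over $\beta$. The term $(\theta,\dots,\theta)$ occurs once, so Lemma 3.2(a) gives
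$$d_Y+vF(z_1,\dots,z_m)=\sum_lF(z_1,\dots,\,d_{Z_l}+v\psi_l,\,\dots,z_m).$$
By (3), every generator on the right has energy at least $\min_l r(Z_l)$. Taking $\psi=F(z_1,\dots,z_m)$ in the definition of $r(Y)$ completes the proof. ∎

## 5. Non-vanishing

**Proposition 5.1.** *If $\Sigma$ is admissible, then $r(\Sigma)\in S(\Sigma)$.*

### 5.1. Instantons on lens space cylinders

Let $(p,b)$ be allowed. Let $\mathbb Z_p$ act on $S^4=\mathbb C^2\cup\{\infty\}$ with weights $(1,-b)$. Regard $(\mathbb C^2\setminus0)/\mathbb Z_p$ as a cylinder running from $\infty$ to $0$. Its trajectories are the $\mathbb Z_p$-invariant instantons on $S^4$. Put
$$\Gamma=\{(x,y)\in\mathbb Z^2:x\equiv by\bmod p\}.$$

We use the following results of Austin and Furuta–Hashimoto [Au, FH, Fu2], in the form given in [Sa1, §4.1].

*For each $k_1,k_2>0$ there is a torus-invariant trajectory $B(k_1,k_2)$ of charge $k_1k_2/p$. Its adjoint isotropy weights are $\pm(k_1-bk_2)$ at $\infty$ and $\pm(k_1+bk_2)$ at $0$. It has index $1$ exactly when the rectangle*
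$$Q=\{|x|\le k_1,\ |y|\le k_2\}$$
*contains no point of $\Gamma$ other than the origin and possibly its corners. Every nonempty moduli space of index $1$ consists of the translates of one such trajectory.*

For any trajectory $B$,
$$\operatorname{ind}D_B\equiv p\,\kappa(B)\pmod 2.\tag{4}$$
Indeed, $\operatorname{ind}D_B$ is the invariant part of the equivariant Dirac index on $S^4$ [Sa1, §4.2]. That index is a virtual real representation of dimension $-p\kappa(B)$. Since $p$ is odd, all nontrivial irreducible real representations of $\mathbb Z_p$ have dimension two, and (4) follows.

Since $2b<p$, the trajectory $B(b,1)$ has index $1$. It runs from $\theta$ to a nontrivial flat connection $\rho$ with adjoint weights $\pm2b$. Its charge is $b/p$, so its Dirac index is odd.

**Lemma 5.2.** *Every trajectory of index $1$ from a nontrivial flat connection to $\rho$ has even Dirac index.*

*Proof.* Suppose not. By (4), the trajectory is $B(k_1,k_2)$ with both $k_1$ and $k_2$ odd. Moreover
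$$k_1+bk_2\equiv\pm2b,\qquad k_1\not\equiv bk_2\pmod p.$$

With the plus sign, $(k_1,2-k_2)\in\Gamma$. This point lies in $Q$, so it must be a corner. That forces $k_2=1$ and $k_1\equiv bk_2$, a contradiction. Therefore
$$k_1\equiv-b(k_2+2)\pmod p.\tag{5}$$
Also $k_1<b$, because $(b,1)\in\Gamma$ and $(k_1,k_2)\ne(b,1)$.

*Case $p=mb+1$.* The point $(1,-m)\in\Gamma$ is not a corner, since $m$ is even. Hence $k_2<m$. Multiplying (5) by $m$ gives $mk_1\equiv k_2+2\pmod p$. Both sides lie in $(0,p]$, so they are equal. But they have opposite parity.

*Case $(p,b)=(12n+5,3n+2)$.* The lattice $\Gamma$ contains $(3,4)$ and $(1,4n+3)$. The first point forces $k_2\in\{1,3\}$ or $k_1=1$.

- If $k_2=1$, then (5) gives $k_1=3n-1$, which is even.
- If $k_2=3$, then (5) gives $k_1=9n>b$.
- If $k_1=1$, the second point forces $k_2\le4n+3$. Then (5) gives $k_2=8n$, which is even.

Each case is a contradiction. ∎

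### 5.2. The cap

Remove neighbourhoods of the three cone points from $-N$, and call the result $C$. It has an incoming end $\Sigma$, an $\mathbb{RP}^3$ end, and two other lens space ends.

By the first admissibility condition, the plumbing has central weight $-1$ and legs $2/1$, $p_1/b_1$, $p_2/b_2$. The odd cone points of $N$ therefore have weights $(1,b_\nu)$, and those of $-N$ have weights $(1,-b_\nu)$. So §5.1 describes the corresponding ends of $C$, with trajectories running outward. Write $B_\nu=B(b_\nu,1)$, and let $\rho_\nu$ be its final limit.

The group $\pi_1(C)$ is the quotient of $\pi_1(\Sigma)$ by the regular fibre, so $H_1(C)=0$. The intersection form is positive definite of rank one. Its determinant is $|H_1(\partial C)|=a$, which is even. Hence **$C$ is spin and $b^+(C)=1$.**

Let $x$ be $\theta$ or a generator of $G_0\oplus G_2$. Let $M_C(x)$ be the moduli space of charge $\kappa_0-E(x)$ with limit $x$ on $\Sigma$, limit $\theta$ on $\mathbb{RP}^3$, and limits $\rho_1,\rho_2$ on the other two ends.

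For $x=\theta$, this is the homotopy class of $\theta_C\#B_1\#B_2$, whose index is $-6+4+4=2$. In general the index is $2-i(x)$. The class $\theta_C\#B_1\#B_2$ has even Dirac index, because $b_1+b_2$ is even. So (2) defines $\Lambda$ on every $M_C(x)$, and Lemma 3.2 applies.

Trajectories on $\mathbb{RP}^3$ have charge at least $1/2>\kappa_0$, so they never occur in limits of these spaces.

Suppose a broken limit has $A_0=\theta_C$. The chain from $\theta$ to $\rho_\nu$ has positive charge congruent to $b_\nu/p_\nu$ modulo $\mathbb Z$. These two chains therefore use at least the charge $\kappa_0$. It follows that $x=\theta$, that there are no other trajectories, and that each chain has total index $1$. Thus the only such limit is $(\theta_C,B_1,B_2)$.

**Lemma 5.3.** *The end of $M_C(\theta)$ at $(\theta_C,B_1,B_2)$ can be cut off along a closed 1-manifold on which $w_1(\Lambda)=1$.*

*Proof.* The obstruction space at $\theta_C$ is $\mathfrak{su}(2)$. We use the usual extended equation, as in [DK, §7.2].

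Choose a self-dual form $\omega$, supported in a small ball with centre $y$, such that $\omega\otimes\mathfrak{su}(2)$ maps onto the obstruction space. Consider pairs $(A,\xi)$, with $\xi$ in the adjoint fibre at $y$, that satisfy the perturbed instanton equation with right-hand side $\omega\otimes\xi$. Here $\xi$ is extended over the ball by radial parallel transport.

The pair $(\theta_C,0)$ is an isolated regular solution of this equation, so unobstructed gluing applies. The extended solutions near the broken limit, framed at $y$, are parametrized by
$$(g_1,g_2,T_1,T_2)\in SO(3)^2\times(T,\infty)^2.$$
Changing the frame acts diagonally on $(g_1,g_2)$. The component $\xi$ defines an equivariant map $\Psi$ to $\mathfrak{su}(2)$. The end of $M_C(\theta)$ is $\Psi^{-1}(0)/SO(3)$, and it is cut out transversely by (A1).

As $T_2\to\infty$, the glued solution converges on compact sets to the one obtained by gluing $B_1$ alone. The symmetric statement holds as $T_1\to\infty$. So $\Psi$ extends continuously, with
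$$\Psi(g_1,g_2,T_1,\infty)=g_1\phi_1(T_1),\qquad\Psi(g_1,g_2,\infty,T_2)=g_2\phi_2(T_2).$$
A zero of $\phi_\nu$ at finite $T_\nu$ would be an irreducible solution of the original equation with index $-6+4=-2$. By (A1) there is none.

Fix the frame by setting $g_1=1$, and restrict to the level set $e^{-T_1}+e^{-T_2}=\epsilon$ for small generic $\epsilon$. Including its two ends, this level set is $SO(3)\times[0,1]$. On one boundary component, $\Psi$ is a nonzero constant $\phi_1$. On the other it is $g\mapsto g\phi_2$, with $\phi_2\ne0$.

The mod 2 homology class of the zero set depends only on these boundary values. We may therefore compute it using
$$(g,t)\longmapsto(1-t)\phi_1+t\,g\phi_2.$$
This map vanishes transversely along one coset of $SO(2)$, at one value of $t$. That circle generates $H_1(SO(3);\mathbb F_2)$. By Lemma 3.2(b) and (4), the value of $w_1(\Lambda)$ on the generator is $b_2\equiv1$. ∎

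*Proof of Proposition 5.1.* For a generator $\beta\in G_2$, the space $M_C(\beta)$ has index $0$ and no broken limits. Define a linear map $c:G_2\to\mathbb F_2$ by $c(\beta)=\#M_C(\beta)$. By (A1), $c(\beta)=0$ when $E(\beta)>\kappa_0$.

Let $x$ be $\theta$ or a generator of $G_0$, so that $M_C(x)$ is a surface. Every trajectory in a broken limit costs at least $2$. On $\Sigma$ this follows from (P). On the lens space ends it holds because all stabilizers have positive dimension. The ends of $M_C(x)$ are therefore of three kinds.

1. There are ends $\breve M(x,\beta)\times M_C(\beta)$, with $\beta\in G_2$. Their total contribution to $w_1(\Lambda)$ is $c(d)$ if $x=\theta$, and $c(vx)$ otherwise.
2. An irreducible solution of index $0$ can be glued to a trajectory $\sigma\to\rho_\nu$ of index $1$, where $\operatorname{Stab}\sigma=U(1)$. The cross-section of such an end is the gluing circle $U(1)/\{\pm1\}$. It contributes $0$, by Lemmas 3.2(b) and 5.2.
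3. When $x=\theta$, there is the end of Lemma 5.3. It contributes $1$.

Hence $c(d)=1$ and $c\circ v=0$. For every $\psi\in G_0$ we get $c(d+v\psi)=1$, so $d+v\psi$ contains a generator of energy at most $\kappa_0$. Thus $\ell(d+v\psi)\in S(\Sigma)$ for every $\psi$. ∎

### 5.3. Proof of Theorem C

Suppose that $\sum n_k[\Sigma_k]=0$ is a nonempty finite relation with all $n_k\ne0$. The corresponding connected sum bounds a homology ball. Attaching 3-handles gives a manifold $W$ with $H_1=H_2=0$, whose boundary consists of $|n_k|$ copies of $\operatorname{sign}(n_k)\Sigma_k$ for each $k$.

Choose perturbations as in §3.1 for $W$ and for the finitely many manifolds $V$ and $C$ involved. Use the same data on all copies of each $\Sigma_k$.

By Proposition 5.1, the numbers $r(\Sigma_k)$ are finite and distinct. Let $r(\Sigma_{k_0})$ be the least. The perturbations can be chosen for both orientations of $W$ at once, so we may assume $n_{k_0}>0$. Then $\Sigma_{k_0}$ is an outgoing end, and every incoming end has strictly larger $r$. This contradicts Proposition 4.1. ∎

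## 6. The examples

### Proof of Theorem B

Let $p=6k+1$ with $k$ odd, so that $p\equiv7\pmod{12}$. The pairs $(3,1)$ and $(p,k)$ are allowed, and
$$\frac13+\frac kp=\frac12-\frac1{6p}.$$
The sphere $\Sigma(2,3,p)$ is $+1$-surgery on a twist knot (see [AL]), and the trace of this surgery is positive definite and simply connected. So $\Sigma(2,3,p)$ is admissible.

Let $\beta$ be a lift with $i(\beta)=2$. Proposition 2.1 gives
$$8E(\beta)=5+\tau_1+\tau_2,\qquad\tau_1=-\tfrac13.$$
Let $f\in(0,p)$ be the odd integer with $f\equiv\pm e\pmod p$. Put $x_h=\pi h/p$ and
$$s(n)=\frac1p\sum_{h=1}^{p-1}\cot(6x_h)\sin(2nx_h).$$
The identity $2\cot x\sin^2fx=\sin2fx+2\sum_{n=1}^{f-1}\sin2nx$ shows that
$$\tau_2=s(f)+2\sum_{n=1}^{f-1}s(n).$$

For $0<n<p$ we have the classical formula $\sum_h\cot x_h\sin2nx_h=p-2n$. It gives
$$s(n)=1-\frac{u_n}3-\frac n{3p},\qquad u_n\in\{0,\dots,5\},\quad u_n\equiv-n\pmod 6.$$
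Summing, and writing $g=p-f$, we obtain
$$24E(\beta)=t+\frac{fg}{f+g},\qquad t=11,\ 5,\ 7\ \text{ for }\ f\equiv1,\ 3,\ 5\pmod 6.\tag{6}$$

Also $24pE(\beta)\equiv-e^2\equiv-1\pmod 8$. By (6), this means $f\equiv-t\pmod8$.

Now assume $E(\beta)\le\kappa_0$, that is, $24E(\beta)\le12-4/p$. Note that $fg/(f+g)$ increases in each variable.

- If $f\equiv1\pmod6$, then (6) is at least $12-1/p$, which is too large.
- If $f\equiv3\pmod6$, then $f\equiv3\pmod{24}$ and $g\equiv4\pmod{12}$. When $f\ge27$ and $g\ge16$, (6) exceeds $12$. So $f=3$ or $g=4$.
- If $f\equiv5\pmod6$, then $f\equiv17\pmod{24}$ and $g\equiv2\pmod{12}$. When $g\ge14$, (6) exceeds $12$. So $g=2$.

Consequently
$$S(\Sigma(2,3,p))\subset\left\{\frac{8p-9}{24p},\ \frac{9p-16}{24p},\ \frac{9p-4}{24p}\right\}.\tag{7}$$
These fractions are in lowest terms. The sets for different $p$ are therefore disjoint, and Theorem C applies. ∎

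### Proof of Theorem A

Let $\Sigma_n=\Sigma(2,4n+1,12n+5)$ with $n$ odd. The pairs $(4n+1,n)$ and $(12n+5,3n+2)$ are allowed, and
$$\frac n{4n+1}+\frac{3n+2}{12n+5}=\frac12-\frac1{2(4n+1)(12n+5)}.$$

Next we construct a positive definite filling. By [AL, proof of Theorem 1], $\Sigma_n$ is an integral surgery on a knot in $Y_0$, the $0$-surgery on the figure-eight knot. The figure-eight knot is amphichiral, so this holds for either orientation of $\Sigma_n$.

The figure-eight knot can be unknotted by one crossing change of either sign. It therefore bounds a null-homologous disc in punctured $\mathbb{CP}^2$. The exterior $U$ of this disc has boundary $Y_0$ and intersection form $\langle1\rangle$, and $H_1(Y_0)\to H_1(U)\cong\mathbb Z$ is an isomorphism.

Attach to $U$ the 2-handle that produces $\Sigma_n$. Its attaching curve generates $H_1(Y_0)$, because $\Sigma_n$ is a homology sphere. The result has $H_1=0$ and intersection form $\langle1\rangle$. So $\Sigma_n$ is admissible.

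Suppose now that $12n+5$ is prime. By Proposition 2.1, every element of $S(\Sigma_n)$ has the form
$$m-\frac{e^2}{8(4n+1)(12n+5)},\qquad(12n+5)\nmid e.$$
The largest prime factor of its reduced denominator is thus $12n+5$. By (7), the corresponding primes for $\Sigma(2,3,7)$ and $\Sigma(2,3,19)$ are $7$ and $19$.

These primes are all different, so the sets $S$ are pairwise disjoint. Theorem C gives linear independence. All the spheres bound rational homology balls by [FS1, AL], so they generate a subgroup $\mathbb Z^\infty\subset\mathcal K$. ∎
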